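\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sD}{\mathsf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Finite time blowup via resonant amplification of fronts\\ for the Ohkitani model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the logarithmically singular surface quasi-geostrophic equation
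\[
\p_t\theta+\nabla^\perp\log(\Lambda)\theta\cdot\nabla\theta=0
\]
on $\T^2$ has $C^\infty$ initial data for which regularity breaks down in finite time. There is no force and no boundary. This disproves Ohkitani's global regularity conjecture and answers a question of Chae, Jeong, Na and Oh.

The data are built from a staircase of monotone fronts. Each front is thinned exponentially at a hyperbolic point created by a wave on the preceding front. The waves are excited by sources weak enough to be compatible with smooth data, and are then amplified by a multiscale front profile, which passes wave energy from its heavy outer steps to its light inner ones. Since every front is stable in the sense of Rayleigh, the errors can be controlled in spite of the logarithmic loss of derivatives.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Ohkitani model}

The generalized surface quasi-geostrophic (SQG) equations are the active scalar equations
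\begin{equation}\label{eq}
\p_t\theta+\nabla^\perp\Gamma\theta\cdot\nabla\theta=0,\qquad \nabla^\perp=(-\p_y,\p_x),
\end{equation}
where $\Gamma$ is a Fourier multiplier. With $\Lambda$ the square root of minus the Laplacian, $\Gamma=\Lambda^{-2}$ gives the Euler equation and $\Gamma=\Lambda^{-1}$ the SQG equation. For $\Gamma=\Lambda^\beta$ the nonlinearity disappears as $\beta\to0$, and a rescaling of time leaves $\Gamma=\log\Lambda$. Ohkitani \cite{Oh} derived this limit and, on numerical evidence, conjectured that its smooth solutions are global; see \cite[Section 1.2]{CJO}. The sign of $\Gamma$ is immaterial, as one may replace $\theta$ by $-\theta$.

The model lies at the edge of the wellposedness theory, which covers $\beta<0$ \cite{CCCGW}. Chae, Jeong and Oh \cite{CJO} showed that for $\Gamma=\log(10+\Lambda)$ it is illposed in each fixed space $H^s$, $s>3$. With Na \cite{CJNO}, they proved that data in $H^{s_0}$, $s_0>4$, nevertheless have a unique local solution in $H^{s(t)}$ for a decreasing function $s(t)>4$, and asked whether such solutions can blow up. The illposedness mechanism does not decide this for smooth data. It carries a frequency $\lambda$ to at most $\lambda^{\exp(Ct)}$, which is harmless in $C^\infty$.

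\subsection{Main result}

\begin{maintheorem}[Blowup from smooth data]\label{main}
Let $\Gamma=\log\Lambda$ or $\Gamma=\log(10+\Lambda)$. There exists $\theta_0\in C^\infty(\T^2)$ such that, for every $s>4$, equation \eqref{eq} has no solution in $L^\infty([0,1];H^s(\T^2))$ with initial data $\theta_0$.
\end{maintheorem}

In particular, the local solution of \cite{CJNO} has a maximal time $T_*\le1$, and $\sup_{t<T_*}\|\theta(t)\|_{H^s}=\infty$ for all $s>4$. By the symmetry $\theta\mapsto\epsilon\theta(\epsilon t,\cdot)$, data that blow up exist in every $C^\infty$ neighborhood of zero. The proof is by contradiction, and gives neither the value of $T_*$ nor a rate.

\subsection{Earlier works on singularity formation}

\noindent\textbf{Generalized SQG equations.}
On the half-plane, blowup is known for multipliers between the Euler and SQG cases \cite{KRYZ,Zl}, by a mechanism that needs the boundary. C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM} obtained blowup on the plane for $-1<\beta<0$, with a force of finite Sobolev regularity. These results do not reach unbounded multipliers.

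\medskip\noindent\textbf{Cascades of layers.}
Building a singularity from ever finer layers is a strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. It has led to unforced blowup from smooth data for the three-dimensional Euler equations \cite{OAI,ABC} and the porous media equation \cite{Zh}. From \cite{OAI,Zh} we take two ideas: to work with exact solutions whose data converge in $C^\infty$, and to propagate a one-sided bound by means of an asymmetric wave profile. In those equations a short wave can grow exponentially. As explained in \cite{CDLM}, equations of the form \eqref{eq} lack this mechanism, and our main task is to replace it.

\medskip\noindent\textbf{Fronts.}
We use contour dynamics (cf.~\cite{HS}) for all level sets at once. Level set coordinates and energy estimates under Rayleigh's condition come from the theory of the hydrostatic Euler equations \cite{Br,Gr,MW}. We also use Orr's transient mechanism \cite{Orr} and the approximation argument of Bona and Smith \cite{BS}.

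\subsection{Toy model and discussion of difficulties}

Consider a thin increasing front whose level sets lie at heights $Z(t,x,b)$ above a central curve and carry the measure $aG(b)\,db$. If the ambient flow moves along the curve with velocity $u$, then to leading order
\begin{equation}\label{toy}
Z_t+\p_x(uZ)+a\,\p_x\cP[Z]=0,\qquad
\cP[Z](b)=\frac12\int\sgn(b-b')\log|Z(b)-Z(b')|\,G(b')\,db'.
\end{equation}
Put $Z=\hbar(b+w)$, where $\hbar_t+\p_x(u\hbar)=0$, and let $F(b)=\frac12\int\sgn(b-b')G(b')\,db'$. Linearizing in $w$ gives
\[
w_t+uw_x+\frac a\hbar\,\p_x(\cA_0w+F\log\hbar)=0,\qquad
\cA_0w=\frac12\int\frac{w(b)-w(b')}{|b-b'|}G(b')\,db'.
\]
The operator $\cA_0$ is self-adjoint on $L^2(G\,db)$, so the front is stable. The model shows three effects.
\begin{itemize}
\item \textbf{Thinning.} Where $u_x>0$ the thickness $\hbar$ decays exponentially. Thus a front of tiny amplitude can produce a large shear $a/\hbar^2$.
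\item \textbf{Amplification.} If $G$ is spread over an interval of length $R$, then $F$ has norm about $R^{3/2}$. We design $G$ so that an eigenfunction of $\cA_0$ has a fixed share of its mass at scale $R$ and a fixed share at scale $1$. A resonant modulation of $\log\hbar$ then excites the inner part with a gain $R^{3/2}$. We call this front a \emph{chain}.
\item \textbf{A new hyperbolic point.} In a gap of the chain there is a level where the fluid moves at the speed of the wave. Particles there see a steady potential, and at its maximum the next front is thinned.
\end{itemize}

Thinning alone does not speed up the dynamics, since it multiplies wave speeds and wavelengths by the same factor. The wave must therefore be imprinted after the thinning. This is done by a \emph{source}, a ripple on a second front which has been thinned far less. The shear keeps the ripple wound up until a prescribed moment. Its size is about $R^{-3/2}$, and $R$ can be an arbitrary power of its frequency. This is why the data are smooth.

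The other difficulty is stability. Standard estimates lose the exponential of the shear, both in size and in the number of derivatives. We keep all level sets graphs, and bound only the \emph{negative} part of the strain along them. The resulting estimates are uniform in the thinning.

\subsection{Further open problems}
The construction uses fronts that wind around the torus, and compactly supported data on $\mathbb R^2$ remain to be treated. It would also be interesting to know whether blowup can occur when the critical points of $\theta_0$ are nondegenerate.

\subsection{Organization of the paper}
Section~\ref{s:pre} contains preliminaries on fronts, and Section~\ref{s:stab} the stability estimate. The chain is designed in Section~\ref{s:chain}. One stage of the cascade is constructed in Section~\ref{s:stage}, and Theorem~\ref{main} is proved in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:pre}

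Fix an even smooth function $0\le\chi_0\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\mathfrak g(y)$ be the multiple of $e^{-1/(1-y^2)}1_{|y|<1}$ with integral one. Note that $|\mathfrak g^{(l)}|\le C_l\mathfrak g^{1/2}$.

\subsection{The equation for a front}
Write $X=(x,y)$, and set $\log\Lambda=0$ on constants. Both multipliers have the form
\[
\Gamma f(X)=c_0f(X)+\int_{\T^2}\sK(X-X')(f(X)-f(X'))\,dX',\qquad
\Big|\nabla^l\Big(\sK-\frac1{2\pi|X|^2}\Big)\Big|\le \frac{C_l}{|X|^{1+l}},
\]
with $\sK$ even. A \emph{front} consists of a measure $\nu=aG(b)\,db\ge0$ on a finite union of intervals $I$, and graphs $Y(x,b)$ that increase with $b\in I$. It represents the scalar $\theta_Y=\int1_{y>Y(x,b)}\,d\nu$, and its \emph{field} $\psi_Y$ is defined by $\nabla\psi_Y=\Gamma\nabla\theta_Y$.

A graph transported by $\nabla^\perp\psi$ satisfies $Y_t=\p_x[\psi(t,x,Y)]$. Since $\p_x\theta_Y=-Y_x\p_y\theta_Y$, a front moving in its own field and an external field $\psi$ obeys
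\begin{equation}\label{front}
Y_t+\cA_YY_x=\p_x[\psi(t,x,Y)],\qquad
\cA_Yf=\iint\sK(x-x',\Delta Y)\,\Delta f\,dx'd\nu(b').
\end{equation}
Here $\Delta f=f(x,b)-f(x',b')$. A material graph outside the front obeys the same equation, as a label of weight zero. Outside the front,
\begin{equation}\label{vel}
-\p_y\psi_Y(x,y)=\iint\sK(x-x',y-Y(x',b'))\,dx'd\nu(b').
\end{equation}
With $X=(x,Y(x,b))$, put $[f]=\sup|\Delta f|/|X-X'|$. Slopes will always be bounded, so
\[
|X-X'|\simeq|x-x'|+|Y(x,b)-Y(x,b')|.
\]
We differentiate these integrals with $x-x'$ and $b-b'$ held fixed. A derivative $\p$ that falls on the kernel then costs only a factor $[\p Y]$.

\subsection{Passive curves}
For a family $Y(t,x,\alpha)$ solving $Y_t=\p_x[\psi(t,x,Y)]$ on $[0,1]$, write
\[
u=-\psi_y(t,x,Y),\qquad D_t=\p_t+u\p_x,\qquad H=\log Y_\alpha.
\]
Then $D_tH=-u_x$. The next lemma needs no lower bound on $Y_\alpha$.

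\begin{lemma}\label{l:pass}
Assume that $|Y_x|\le2$ and $\int_0^1\|(u_x)_-\|_\infty dt\le2$, and that $|\nabla^m\psi|\le C_m\lambda^m$ for $m\ge1$ within distance $1/\lambda$ of the curves. Let $Y(0)=Y_0(\alpha)$, with $Y_0'\le1$ and $|\p_\alpha^m\log Y_0'|\le\lambda$ for $m\ge1$.
\begin{enumerate}
\item For $m\ge1$ we have $|\p_x^mY|+|\p_x^mH|\le C_m\lambda^{5m}$. Each mixed derivative is bounded by a power of $\lambda$.
\item Given $m$, there is $C$ with the following property. Suppose $\|\nabla\psi_1\|_{C^{m+5}}\le\epsilon\le\lambda^{-C}$ within distance $\epsilon^{1/2}$ of some of the curves. For the field $\psi+\psi_1$ these curves remain graphs, and $(Y,u,H)$ changes by $(Y_1,u_1,H_1)+O(\lambda^C\epsilon^2)$ in $C^m$. Here $(Y_1,u_1,H_1)=O(\lambda^C\epsilon)$ solves, with zero data,
\begin{equation}\label{lin}
D_tY_1+u_xY_1=\p_x[\psi_1(x,Y)],\quad u_1=-\p_y\psi_1-\psi_{yy}Y_1,\quad D_tH_1=-\p_xu_1-u_1H_x.
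\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
If $D_tf+nu_xf=g$ with $n\ge0$, then $\|f(t)\|_\infty\le e^{2n}(\|f(0)\|_\infty+\int\|g\|_\infty)$. For $m\ge2$ the function $\p_x^mY$ solves such an equation with $n=m+1$. The right side is a sum of products $\nabla^l\psi\prod\p_x^{m_i}Y$ with $m_i<m$ and $l+\sum(m_i-1)=m+1$. Induction gives $|\p_x^mY|\le C_m\lambda^{5m-7}$. Likewise $\p_x^mH$ solves such an equation with $n=m$, which gives its bound. For mixed derivatives, induct on the total order and then on the number of $\alpha$ derivatives.

The change of $(Y,H)$, and its difference from $(Y_1,H_1)$, satisfy triangular systems of the same form. Under a bootstrap assumption their forcing terms are $O(\lambda^C\epsilon)$ and $O(\lambda^C\epsilon^2)$ respectively. This proves (2).
\end{proof}

\subsection{Thin fronts}
\begin{lemma}\label{l:thin}
Let $Y=Y_c(x)+Z(x,b)$ for $|b|\le\lambda$, with $Z(x,0)=0$, $|Y_x|\le2$ and $e^{-\lambda}\le Z_b\le\epsilon$. Put $p=\p_xY_c$. Assume that $p$ and $G$ are bounded by $\lambda$ in $C^{2m+2}$, and that $|\p^\beta Z_b|\le\lambda Z_b$ for $|\beta|\le2m+2$. Then
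\[
\cA_YY_x=a\mathcal B(x)+a\,\p_x\Big(\cP[Z]-\tfrac12F\log(1+p^2)\Big)+O_{C^m}(a\lambda^C\epsilon^{1/4}),\qquad\|\mathcal B\|_{C^m}\le\lambda^C.
\]
\end{lemma}

\begin{proof}
Define $\mathcal B$ so that the error vanishes at $b=0$. After at most $2m$ differentiations, the integrand of $\cA_YY_x$ is $O(\lambda^C/|X-X'|)$. Hence all terms are $O(a\lambda^C)$ in $C^{2m}$. By interpolation it suffices to bound the error by $a\lambda^C\epsilon^{1/2}$ in $C^0$.

Let $z=x-x'$ and $\ell=\epsilon^{1/2}$. On $|z|\ge\ell$, setting $Z=0$ changes the integrand by $O(\lambda^C\epsilon/z^2)$, and the result is independent of $b$. On $|z|\le\ell$, put $D=Z(x,b)-Z(x,b')$, keep the principal part of $\sK$, and expand in $z$. Up to $O(\lambda^C\ell)$ after integration in $b'$, we obtain
\[
\frac1{2\pi}\int_{-\ell}^\ell\frac{D_x+zp_x}{z^2+(D+zp)^2}\,dz
=\frac{D_x}{2|D|}-\sgn(D)\frac{pp_x}{2(1+p^2)}+O(\lambda^C\ell).
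\]
This is the asserted main term.
\end{proof}

\section{Stability of monotone fronts}\label{s:stab}

The parameters in this section are local to it. They are a wavenumber $k\ge1$, a thickness $h$, a bound $B$, and a number of periods $P$. Put $\sD=(k^{-1}\p_x,\p_b)$ and
\[
\|f\|_m=\frac{k^{1/2}}h\sum_{|\beta|\le m}\|\sD^\beta f\|_{L^2(\T\times I)},\qquad
\|f\|_G=\|G^{1/2}f\|_0.
\]
Let $Y^a$ solve \eqref{front} with residual $\fr$ on a time interval $\mathcal T=[t_0,t_1]\subset[0,1]$, and let $u^a=-\psi_y(t,x,Y^a)$. Fix $m\ge20$, and assume the following for derivatives of order at most $2m+3$.
\begin{itemize}
\item[(F1)] The components of $I$ have lengths and mutual distances at least $1/B$. Moreover $|G^{(l)}|\le BG^{1/2}$, $k+\operatorname{diam}I\le e^B$ and $ka|\mathcal T|/h\le P$.
\item[(F2)] We have $|Y^a_x|\le2$, $|\sD^\beta Y^a|\le2$ for $\beta\neq0$, and $Y^a(x,b)-Y^a(x,b')\ge h(b-b')/B$ for $b>b'$. Moreover $[\sD^\beta Y^a]\le B$ and $\frac ah\int[\sD^\beta Y^a_x]\,dt\le P^{-1/2}$.
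\item[(F3)] Within distance $h/P$ of the curves, $hk(1+\|\nabla\psi\|_{C^{2m+3}})\le1$. Moreover $\int\|(u^a_x)_-\|_\infty dt\le2$. Finally, $k|\sD^\beta u^a|\le B$ if $\beta_2\ge1$, and $k|\sD^\beta u^a|\le1$ if $\beta_2=0$ and $\beta_1\ge2$.
\end{itemize}

\begin{proposition}\label{p:stab}
There are $C,\gamma_0>0$, depending only on $m$, with the following property. Suppose $C\le B\le P^{\gamma_0}$ and
\[
\epsilon:=\|(Y-Y^a)(t_0)\|_{2m}+\int_{\mathcal T}\|\fr\|_{2m}\,dt+e^{-B}\le P^{-18/5}.
\]
Then \eqref{front} has a solution on $\mathcal T$ with data $Y(t_0)$, unique among $C^2$ fronts, and $\eta=Y-Y^a$ satisfies
\begin{gather}
\sum_{i\le m}\|(k^{-1}\p_x)^i\eta\|_G\le C\epsilon,\qquad\|\eta\|_m\le P^C\epsilon,\label{st1}\\
h^{-1}\|\eta\|_\infty+[\eta]+[k^{-1}\eta_x]\le 2P^{-21/20}.\label{st2}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1: Regularization.}
For $\ve\le\ve_0=e^{-B^2}$, let $L=\log(1/\ve)$ and replace $\sK$ by $\sK_\ve=(1-\chi_0(|X|/h\ve))\sK$. The curves are then transported by a smooth vector field, so a solution $Y^\ve$ exists as long as the bounds below hold. By (F1) and (F2),
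\begin{equation}\label{schur}
\iint_{|X-X'|\ge h\ve}\frac{dx'db'}{|X-X'|^2}\lesssim\frac{BL}h,\qquad
\iint_{|X-X'|\le2h\ve}\frac{dx'db'}{|X-X'|}\lesssim B\ve.
\end{equation}
Let $C_*\le e^{CB}$ denote a fixed power of $PBk(1+\operatorname{diam}I)$. By the second bound, the regularization changes $\int\|\fr\|_{2m}$ by at most $C_*\ve\le\epsilon$.

\smallskip\noindent\textbf{Step 2: Energy estimates.}
Let $\kappa=P^{-101/100}/L$, with value $\kappa_0$ at $\ve=\ve_0$. For $\eta=Y^\ve-Y^a$ define
\[
\mathcal N_G=\sum_{|\beta|\le2m}\kappa^{\beta_2}\|\sD^\beta\eta\|_G,\qquad
\mathcal N=\sum_{|\beta|<2m}\kappa^{\beta_2}\|\sD^\beta\eta\|_0.
\]
We make the bootstrap assumption
\begin{equation}\label{boot}
\kappa_0^{\beta_2}\big(h^{-1}\|\sD^\beta\eta\|_\infty+[\sD^\beta\eta]\big)\le P^{-21/20},\qquad|\beta|\le m.
\end{equation}
The self-induced terms in the equation for $\eta$ are $\cA_{Y^\ve}\eta_x+(\cA_{Y^\ve}-\cA_{Y^a})Y^a_x$. Apply $\sD^\beta$ and put $g=\sD^\beta\eta$. We get $\cA_{Y^\ve}g_x$, together with averages over $\vartheta\in[0,1]$ of terms
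\[
ka\iint\p_y^n\sK_\ve(x-x',\Delta Y^a+\vartheta\Delta\eta)\prod_{i=0}^n\Delta(\sD^{\beta^i}f_i)\,G^{(l)}(b')\,dx'db',\qquad f_i\in\{Y^a,\eta\}.
\]
Each term carries $\beta_1+1$ derivatives in $x$ and $\beta_2$ in $b$. At least one $f_i$ equals $\eta$, and each such factor has order at most $|\beta|$.

Estimate the $\eta$ factor of highest order in $L^2$, and all others in $[\,\cdot\,]$. The remaining $\eta$ factors have order at most $m$, so \eqref{boot} applies to them. By \eqref{schur}, Schur's test and $|G^{(l)}|\le BG^{1/2}$, the integral costs $B^CLka/h$ in either of the norms $\|\cdot\|_G$ and $\|\cdot\|_0$. Every term also has a small factor, for one of three reasons:
\begin{itemize}
\item there is a second $\eta$ factor, which gives $P^{-21/20}$;
\item some factor $Y^a$ carries an $x$ derivative, and the last bound of (F2) applies;
\item the only $\eta$ factor carries all $x$ derivatives, and so has fewer than $\beta_2$ derivatives in $b$, which gives $\kappa$.
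\end{itemize}

The operator $\cA_{Y^\ve}$ is symmetric on $L^2(G)$, so
\[
\langle\cA_{Y^\ve}g_x,g\rangle=-\tfrac12\langle(\p_x\cA_{Y^\ve}-\cA_{Y^\ve}\p_x)g,g\rangle.
\]
The commutator is a term of the kind just treated. In the unweighted estimate, we split $\cA_{Y^\ve}g_x$ into a transport term and an integral of $g_x$ against $G$. The coefficient of the first has an $x$ derivative with the same small factor. The second is at most $B^CL(ka/h)\kappa^{-\beta_2}\mathcal N_G$.

The external terms are $u^ag_x+(\beta_1+1)u^a_xg$, together with terms that contribute a bounded rate by (F3) and \eqref{boot}. The displayed terms contribute $-(\beta_1+\frac12)\int u_x^ag^2$, with or without the weight $G$. Thus only $(u^a_x)_-$ enters. Gr\"onwall's inequality gives, for $\gamma_0$ small,
\begin{equation}\label{energy}
\mathcal N_G\le C\epsilon\exp\Big(L\int\mathfrak b\Big),\qquad
\mathcal N\le B^CLP\epsilon\exp\Big(L\int\mathfrak b\Big),\qquad
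B^2\int_{\mathcal T}\mathfrak b\,dt\le P^{-1/50},
\end{equation}
where $\mathfrak b=B^C\frac ah\big(kP^{-21/20}+\sum_\beta[\sD^\beta Y_x^a]\big)$.

\smallskip\noindent\textbf{Step 3: The case $\ve=\ve_0$.}
Now $L=B^2$, so the exponentials in \eqref{energy} are bounded. By the Sobolev inequality at scale $\kappa_0$ in $b$, the left side of \eqref{boot} is at most $B^C\kappa_0^{-3/2}\mathcal N\le B^CP^{2.515-3.6}$. This improves \eqref{boot} by a factor $2$, and proves \eqref{st1} and \eqref{st2} for $Y^{\ve_0}$.

\smallskip\noindent\textbf{Step 4: Removal of the regularization.}
The estimates with $\beta=0$ use only bounds on $[Y_x]$ and on the external velocity. Consider two fronts satisfying \eqref{st2}, each solving \eqref{front} or its regularization at a scale at most $2\ve$, with residuals that differ by $\fr$. Their difference $\eta$ satisfies
\begin{equation}\label{diff}
\begin{aligned}
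\tfrac d{dt}\|\eta\|_G&\le(\mathfrak bL+\mathfrak c)\|\eta\|_G+\|\fr\|_G+C_*\tfrac{ka}h\ve,\\
\tfrac d{dt}\|\eta\|_0&\le(\mathfrak bL+\mathfrak c)\|\eta\|_0+\|\fr\|_0+C_*\tfrac{ka}h\big(\ve+L\|k^{-1}\eta_x\|_G\big),
\end{aligned}
\end{equation}
where $\int\mathfrak c\le C$.

Take $\ve=2^{-i}\ve_0$ and argue by induction on $i$. While \eqref{boot} holds, \eqref{energy} gives $\|Y^\ve-Y^a\|_{2m-1}\le C_*\ve^{-1/20}$. Apply the first line of \eqref{diff}, interpolate in $x$, and apply the second line. This yields $\|Y^\ve-Y^{2\ve}\|_0\le C_*\ve^{3/4}$, and by interpolation $\|Y^\ve-Y^{2\ve}\|_{m+4}\le C_*\ve^{1/5}$. These bounds sum to at most $e^{-B^2/10}$. So \eqref{boot} persists for every $i$, and the limit has the stated properties.

Finally, let two $C^2$ solutions agree at some time. On a short interval, \eqref{diff} bounds their difference by a constant times $\ve^{1/2}$ for every $\ve$. This gives uniqueness.
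\end{proof}

\section{The amplifying profile}\label{s:chain}

\noindent\textbf{Conventions.}
From now on $S$ is the large parameter. We choose, in this order, a small $\gamma$ with $1/\gamma\in\mathbb N$, a large $A$, an integer $K\ge K_0(\gamma,A)$, and $S\ge S_0(K)$. Put
\[
\rho=S^{-\gamma},\qquad R=S^K,\qquad j=K/\gamma.
\]
Exponents denoted by $C$ depend only on the number of derivatives involved. Implicit multiplicative constants may depend on $K$. We write $f\la g$ for $f\lesssim\rho^{-C}g$, and call a quantity \emph{negligible} if it is $O(S^{-l})$ for every $l$. Henceforth $\cA_0$ denotes the slightly regularized operator
\[
\cA_0f(b)=\frac12\int\frac{f(b)-f(b')}{((b-b')^2+S^{-2})^{1/2}}\,G(b')\,db',
\]
and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(G\,db)$.

\begin{lemma}\label{l:chain}
There is an even density $G$, whose support $I$ consists of the $4(j+1)$ intervals with centers $\pm2\rho^{-i},\pm3\rho^{-i}$ and radius $\rho^{2-i}$, $0\le i\le j$, such that $|G^{(l)}|\la G^{1/2}$ and the following hold.
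\begin{enumerate}
\item On odd functions, $\cA_0$ has a simple eigenvalue $c=1+o(1)$ at distance $\gtrsim\rho^{3/2}$ from the rest of the spectrum. The normalized eigenfunction $e$ satisfies $|\langle F,e\rangle|\simeq R^{3/2}$.
\item Let $U(b)=\frac12\int\frac{G(b')db'}{|b-b'|}$ and $\Pi(b)=\frac12\int\frac{e(b')G(b')db'}{|b-b'|}$. There is $b_c$ with
\[
b_c-3\simeq1,\qquad U(b_c)=c,\qquad -U'(b_c)\simeq1,\qquad|\Pi(b_c)|\simeq1.
\]
All derivatives of $U$ and $\Pi$ are bounded on a fixed neighborhood of $b_c$.
\item We have $\|e^{is\cA_0}f\|_{H^l(I)}\la(1+|s|)^{l+1}\|f\|_{H^l(I)}$ and $\|e\|_{H^l(I)}\la1$. On odd functions orthogonal to $e$, the operator $(\cA_0-c)^{-1}$ has norm $\la1$ in $H^l(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Point masses.}
Place a mass $m_i\rho^{-i}$ at each of the four points of level $i$. The analogue of $\cA_0$ on odd vectors is a symmetric matrix in an orthonormal basis. Its $i$th diagonal block is
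\[
m_i\mathcal L+\frac56\sum_{l>i}m_l+O(\rho),\qquad
\mathcal L=\begin{pmatrix}17/20&-2/5\\-2/5&23/30\end{pmatrix}.
\]
The top eigenvalue of $\mathcal L$ is $\lambda_*=1.21\ldots$, with eigenvector $e_*=(1,-\varkappa)$, $\varkappa=0.90\ldots$. Since $\lambda_*>5/6$, the triangular system $m_i\lambda_*+\frac56\sum_{l>i}m_l=1$ has a positive solution. By the implicit function theorem, we may adjust it by $O(\rho)$ so that every block has top eigenvalue exactly $1$.

For $y,y'\in\{2,3\}$, the entry joining the points $y\rho^{-i}$ and $y'\rho^{-i-1}$ is
\[
-\rho^{3/2}\sqrt{m_im_{i+1}}\;y/y'^2+O(\rho^{7/2}).
\]
Entries joining more distant levels are $O(\rho^3)$. Both $2-3\varkappa$ and $\frac14-\frac\varkappa9$ are nonzero. So the compression to the $j+1$ top eigenvectors is $1+\rho^{3/2}(\mathcal M+o(1))$, where $\mathcal M$ is a fixed tridiagonal matrix with nonzero entries next to the diagonal. Such a matrix has simple eigenvalues, and its eigenvectors have nonzero first and last components.

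By degenerate perturbation theory, there is therefore a simple eigenvalue with the required gap. On the levels $0$ and $j$, its eigenvector tends to nonzero multiples of $e_*$.

\smallskip\noindent\textbf{Step 2: Smoothing.}
Spread each mass over its interval with the profile $\mathfrak g$. The part of $\cA_0$ acting within the intervals annihilates locally constant functions, and is $\gtrsim\rho^{-2}$ on their orthogonal complement. The remaining part is bounded, and its compression to locally constant functions is the above matrix up to $O(\rho^2)$. Taking a Schur complement, we see that the eigenvalues near $1$ move by $O(\rho^2)$, and the eigenvector by $o(1)$.

Since $F=\cA_0b$ up to the regularization, $\langle F,e\rangle=c\langle b,e\rangle+o(R^{3/2})$. This has size $R^{3/2}$ because $2-3\varkappa\ne0$. For bounded $b>3$, as $S\to\infty$,
\[
U(b)\to1+m_0\Big(\frac b{b^2-4}+\frac b{b^2-9}-\lambda_*\Big),\qquad
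\Pi(b)\to\mathrm{const}\cdot\Big(\frac2{b^2-4}-\frac{3\varkappa}{b^2-9}\Big)\ne0.
\]
This proves (1) and (2).

\smallskip\noindent\textbf{Step 3: Regularity.}
Since $|G^{(l)}|\la G^{1/2}$, the operator $\cA_0$ and its iterated commutators with $\p_b$ have norm $\la1$ on $L^2(G)$. Unitarity and induction give $\|\p_b^le^{is\cA_0}f\|_{L^2(G)}\la(1+|s|)^l\|f\|_{H^l(I)}$. Moreover, $\cA_0$ is multiplication by a real function plus an operator of norm $\la1$ from $L^2(G)$ to $L^2(I)$. This gives the unweighted bound.

The spectral projection onto $e$ and the reduced resolvent are smooth functions of $\cA_0$, varying on the scale $\rho^2$. They can thus be written as integrals of $e^{is\cA_0}$. Applying the projection to $F$, for which $\|F\|_{H^l(I)}\la R^{3/2}$, gives the bound on $e$.
\end{proof}

\section{Construction of one stage}\label{s:stage}

\subsection{Specification of the construction}
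The following property is reproduced at each stage. Put $N=\exp((\log S)^{4/5})$.

\begin{definition}
A field $\psi$ is \emph{$S$-stretching} if it transports a family of graphs $Y(t,x,\alpha)$, $0\le t\le1$, with labels in an interval $J$ of length at most $2$, and there are $\alpha_*\in J$ and $x_*\in\T$ such that the following hold.
\begin{itemize}
\item[(S1)] $|\nabla^m\psi|\le C_mS^{6m}$ for $m\ge1$, within distance $S^{-2}$ of the curves. The data $Y_0(\alpha)$ are as in Lemma~\ref{l:pass} with $\lambda=S$.
\item[(S2)] Both $|Y_x|$ and $\int\|(u_x)_-\|_\infty dt$ are at most $1-1/\log S$. On the \emph{central curve} $Y_c=Y(\cdot,\cdot,\alpha_*)$ we have $\psi_{yy}\ge1/\log S$.
\item[(S3)] The thinning $\Theta=1/Y_\alpha(1,x_*,\alpha_*)$ satisfies $\frac12\le\log\Theta/(\log S)^{3/2}\le2$. Moreover $\alpha_*+S^{-1}\in J$, $Y_c(1,x_*)-Y(1,x_*,\min J)\ge S^{-2}$, and
\begin{equation}\label{mono}
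Y_\alpha(t,x,\alpha)\ge N^{-1}Y_\alpha(1,x_*,\alpha')\quad\text{for all $t,x$ and }\alpha\le\alpha'\le\alpha_*.
\end{equation}
\item[(S4)] Let $x_c(t)$ be the trajectory on the central curve with $x_c(1)=x_*$. Along it, $|u_x|\le N$ and $|\psi_{yy}/S-1|\le S^{-1/5}$ for $t\ge1-S^{-1/4}$.
\end{itemize}
\end{definition}

Fix such a field, and take $G,c,e,b_c$ from Lemma~\ref{l:chain}. The parameters of the stage are as follows.
\begin{center}
\begin{tabular}{|l|l|}\hline
$d=S^{-A}$, $\ k=S^{-1/2}/d$&distance from the source to the chain; wavenumber\\
$r=R^{-A}$, $\ h=r/\Theta$&inner scale of the chain, in labels and at the final time\\
$a=Sdh/c$, $\ \omega=ka/h=S^{1/2}/c$&amplitude of the chain; frequency of the wave\\
$P=S^{1/100}$&number of periods\\
$E=(\log\Theta)^{3/2}$, $\ \mu=E/P$&exponent and rate of the next thinning\\ \hline
\end{tabular}
\end{center}
Note that $N$ and $E$ are $S^{o(1)}$, while $h$ and $a$ are negligible. We use the variables
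\[
\sigma=k(x-x_c(t)),\qquad\tau=P-\omega(1-t),
\]
and call $|\tau|\le P$ the \emph{window}. Define an even Schwartz function $\mathcal V$, with frequencies in $\rho\le|\xi|\le2/\rho$, and its companions $f$ and $V$, by
\[
\widehat{\mathcal V''}=\widehat{\chi_0}(\xi)\big(\chi_0(\rho\xi)-\chi_0(\xi/\rho)\big),\qquad
\hat f=i\sgn(\xi)\widehat{\mathcal V},\qquad
V=\frac{\mu^2\mathcal V}{U'(b_c)\Pi(b_c)}.
\]
Then $\mathcal V''=\chi_0+O(\rho)$. The smallness of its negative part will prevent folding.

\medskip\noindent\textbf{The chain} has measure $aG\,db$ and initial curves $Y_0(\alpha_*+rb)$.

\medskip\noindent\textbf{The source} lies below the chain. Put $q(\alpha)=c\,(Y_c(1,x_*)-Y(1,x_*,\alpha))/d$. Start from the front with curves $Y_0(\alpha)$ and measure $R^{-1}\mathfrak g(2(q-c))\,|dq|$. To it add $\phi(0)$, where $\phi$ is the scalar transported by $\nabla^\perp\psi$ with final value
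\[
\phi\big(1,x,Y_c(1,x)-dq/c\big)=\delta\,\chi(q)f(\sigma-qP)\chi_0(\sigma/S),\qquad\chi(q)=\chi_0\Big(\frac{q-c}{\rho^2}\Big).
\]
Here
\[
\delta=-\frac{cSd^2\mu^2}{2\pi\langle F,e\rangle U'(b_c)\Pi(b_c)},\qquad
|\delta|\simeq Sd^2\epsilon_0,\qquad\epsilon_0:=\mu^2R^{-3/2}.
\]
Integrating \eqref{mono} in $\alpha'$, or with $\alpha'=\alpha$, shows that on the labels of the source
\begin{equation}\label{gap}
Y_\alpha\gtrsim d/N,\qquad Y_c-Y\gtrsim d/N\qquad\text{for all }t,x.
\end{equation}
So by Lemma~\ref{l:pass}, the flow map there and its inverse have derivatives bounded by powers of $k$. Hence $\|\phi(t)\|_{C^m}\le R^{-3/2}k^{C}$. In particular the source is again a front, and it adds $O(R^{-1}k^{C})$ to the data in $C^m$.

\medskip
Adding these fronts perturbs the earlier ones, and later fronts will be added as well. We therefore let the source and the chain move in their own fields and in an external field $\psi^{\rm out}+\psi^{\rm in}$. We assume that $\psi^{\rm out}$ obeys the bounds of (S1), with larger constants, within distance $S^{-2}/2$ of the curves, and that there
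\begin{equation}\label{adm}
\|\nabla(\psi^{\rm out}-\psi)\|_{C^{1000}}\le R^{-1/6},\qquad\|\nabla\psi^{\rm in}\|_{C^{1000}}\le\Theta^{-3}.
\end{equation}

\begin{proposition}\label{p:stage}
Under these assumptions the following hold.
\begin{enumerate}
\item The source and the chain remain fronts, within $R^{-1/7}$ of the curves $Y$ with the same labels. Each is covered by at most two applications of Proposition~\ref{p:stab}, in which the number of periods is at least $S^{1/100}$ and all parameters lie between $\Theta^{-2}$ and $\Theta$. The same holds on $[0,t]$ if \eqref{adm} is known only on $[0,t]$.
\item If $\psi^{\rm in}=0$, the total field is $S'$-stretching, where $\log S'=\log\Theta+O(\log S)$. The new label interval $J'\subset J$ lies in a gap of the chain, and its curves stay at distance at least $2S'^{-2}$ from the source and the chain.
\end{enumerate}
\end{proposition}

The rest of this section is the proof. Unless stated otherwise, bounds include a fixed number of derivatives in $(\sigma,b)$; the $1000$ derivatives in \eqref{adm} are more than enough. All estimates run forward in time. The mutual fields of the two fronts are estimated under the bootstrap assumption that they stay at distance $\gtrsim d/N$, which (1) and \eqref{gap} improve.

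\subsection{The source}
By Lemma~\ref{l:pass}(2), replacing $\psi$ with $\psi^{\rm out}$ changes $(Y,u,H)$ by $O(R^{-1/6}S^C)$. In particular Lemma~\ref{l:pass} applies to $\psi^{\rm out}$ too.

As approximate solution for the source, take its passive transport by $\psi^{\rm out}$. The residual is $O(R^{-1}k^C)$. After rescaling the label $q$, conditions (F1)--(F3) hold with the wavenumber, $1/h$, $B$ and $P$ of Section~\ref{s:stab} equal to successively larger fixed powers of $k$. The conditions involving the amplitude hold because the mass is $O(1/R)$. By Proposition~\ref{p:stab}, the true curves differ from the passive ones by $O(R^{-1}k^C)$.

Near the central curve, the field of the source is therefore
\begin{equation}\label{src}
\psi^{\rm src}=\psi_0+\psi_1+O(R^{-5/3}k^C),\qquad\psi_1=-\sK*\phi,
\end{equation}
where $\psi_0$ is the field of the unrippled source transported by $\psi^{\rm out}$. Let $Y^e(t,x,b)$, $|b|\le4R$, be the passive curves of $\psi^{\rm out}+\psi^{\rm src}$ with data $Y_0(\alpha_*+rb)$. At $b=0$, let $u^e$ be their velocity, and put
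\[
\hbar=Y^e_b,\qquad\sH=\log\hbar-\tfrac12\log(1+(Y^e_x)^2).
\]
Then $h/N\lesssim\hbar\lesssim r$.

\begin{lemma}\label{l:burst}
We can write $(u^e,\log\hbar,\sH)=(\bar u,\bar H,\bar\sH)+(\tilde u,\tilde H,\tilde\sH)$ with the following properties. For every $m\ge1$, the $m$th $x$ derivatives of $\bar u,\bar H,\bar\sH$ are $O(S^{Cm})$, with $C$ independent of $m$. Moreover $\tilde u=O(\epsilon_0dS^C)$. Each of $\tilde H$ and $\tilde\sH$ equals
\[
1_{\tau\ge-P}\Big(H^0+O_{L^2(d\sigma)}(\epsilon_0P^{-10})\Big)+O(\epsilon_0dS^C),
\]
where
\[
H^0=\int\tilde\chi(q)f(\sigma-q\tau)\,dq,\qquad\tilde\chi(q)=-\frac{\delta c^2}{Sd^2}\frac{\chi(q)}{q^3}.
\]
\end{lemma}

\begin{proof}
Let the barred quantities be those of $\psi^{\rm out}$, plus the linear response \eqref{lin} to $\psi_0$. By Lemma~\ref{l:pass}(1), the curves of $\psi^{\rm out}$ satisfy $[\p_x^mY]\lesssim S^{Cm}$. So along the central curve the $m$th derivative of $\nabla\psi_0$ is $O(R^{-1}k^CS^{Cm})$, and the first claim follows.

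By \eqref{src} and Lemma~\ref{l:pass}(2), what remains is the solution of \eqref{lin} for $\psi_1$, with the coefficients of $\psi$, up to $O(R^{-5/3}k^C)$. Let $\mathcal S(t)=\exp\int_t^1u_x$ be the stretching along $x_c$; it is at least $e^{-1}$. Let $t_1$ be the last time at which $\mathcal S=S$, or $0$ if there is none.

\smallskip\noindent\textbf{Times $t\ge t_1$.}
In the coordinates $\tilde x=x-x_c$ and $\tilde y=y-Y_c(t,x)$, the velocity is
\[
(u_x\tilde x-\psi_{yy}\tilde y,\,-u_x\tilde y)+O\big(S^C(\tilde x^2+\tilde y^2)\big).
\]
The linear flow is bounded by $S^C$, and the support of $\phi$ has size $dS^C$. Hence, up to $O(|\delta|dS^C)$,
\[
\phi=\delta\chi(q)f(\mathcal S\sigma-q\Sigma),\qquad q=-\frac{c\tilde y}{\mathcal Sd},\qquad
\Sigma(t)=P-\omega\int_t^1\mathcal S^2\frac{\psi_{yy}}S\,dt'.
\]
Replace $\sK$ by its principal part, and the central curve by its tangent line, of slope $p$. Taking the Fourier transform in $x$ gives
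\begin{equation}\label{orr}
\psi_1=-\frac\delta{4\pi}\iint\frac{\chi(q)\hat f(\xi)}{q+c\tilde y/(\mathcal Sd)}
\exp\Big(i\xi(\mathcal S\sigma-q\Sigma)-\frac{|\xi|-ip\xi}{1+p^2}\,k\mathcal S\Big(\tilde y+\frac{\mathcal Sdq}c\Big)\Big)d\xi\,dq.
\end{equation}
The error in \eqref{orr} has $l$th derivatives $O(|\delta|S^Cd^{1-l})$. Through \eqref{lin}, it contributes $O(\epsilon_0dS^C)$ to $u_1$, $H_1$ and $\p_xY_1$.

The function $\Sigma$ is increasing by (S2). By (S4) it equals $\tau+O(PS^{-1/5})$ in the window. So $\Sigma\le-P/2$ for $\tau\le-P$. Each integration by parts in $q$ then gains $1/(P\rho^3)$, and the integral in \eqref{orr} is negligible before the window.

\smallskip\noindent\textbf{Times $t\le t_1$.}
Write $\sK*\phi$ as an integral over positions at time $1$. By the one-sided bound in (S2), each level set in the support of $\phi$ is stretched by a factor $\gtrsim S$ between the times $t$ and $1$. By \eqref{gap} and Lemma~\ref{l:pass}(1), each derivative in $\sigma$ along a level set therefore costs at most $N/(kSd)+S^C/k\le S^{-1/3}$ on all factors other than $f$. Integrating $f$ costs $1/\rho$. Thus $\psi_1$ is negligible.

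\smallskip\noindent\textbf{The window.}
We have $kd=S^{-1/2}$. By (S4) we may set $\mathcal S=1$ and $\Sigma=\tau$ in \eqref{orr} and drop the last term in the exponent. In \eqref{lin} we may set $D_t=\omega\p_\tau$ and $\psi_{yy}=S$, and drop $u_xY_1$ and $u_1H_x$. The resulting system has the solution
\[
Y_1=\frac{\delta c}{2Sd}\int\frac{\chi(q)}{q^2}f(\sigma-q\tau)\,dq,\qquad
u_1=-\frac{\delta c}d\int\frac{\chi(q)}{q^2}f(\sigma-q\tau)\,dq,\qquad H_1=H^0,
\]
which is negligible at $\tau=-P$ and for $|\sigma|\ge P^2$. The relative $L^2$ errors are $\la PS^{-1/5}$, and the two time integrations cost $P^2$. The product is less than $P^{-10}$. Finally, $\p_xY_1$ is smaller than $H^0$ by the factor $kd$, so $\tilde\sH$ has the same leading term.
\end{proof}

\subsection{The wave on the chain}
We seek an approximate solution of the form
\[
Y^a=Y^e+\xi_c(t,x)+\xi,\qquad\xi=\bar\xi+hw,
\]
where $\xi_c$ and $\xi$ are $O(hR^C)$ and $\xi$ is odd in $b$. Apply Lemma~\ref{l:thin} to $Y^e+\xi$, with $\lambda=R^C$ and $\epsilon\simeq r$. Let $\xi_c$ solve $\p_t\xi_c+\p_x(u^e\xi_c)=-a\mathcal B$ with zero data. Adding $\xi_c$ changes $\cA_YY_x$ by $O(a^2R^C)$.

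Across the chain, the passive velocity and $\log Y^e_b$ vary by $O(rR^C)$. Terms quadratic in $\xi_c+\xi$ from the external field are $O(h^2R^C)$. For $A$ large, the residual is therefore
\begin{equation}\label{res}
\fr=\xi_t+\p_x(u^e\xi)+a\,\p_x\big(\cP[b+\xi/\hbar]+F\sH\big)+O(hR^{-10}).
\end{equation}

\noindent\textbf{Step 1: The slow part.}
Starting from $\xi^0=0$, solve with zero data, for all $|b|\le4R$,
\[
\p_t\xi^{n+1}+\p_x(\bar u\xi^{n+1})=-a\,\p_x\big(\cP[b+e^{-\bar H}\xi^n]+F\bar\sH\big).
\]
We have
\begin{equation}\label{Pexp}
\cP[b+w]-\cP[b]=\frac12\int\sgn(b-b')\log\Big(1+\frac{w(b)-w(b')}{b-b'}\Big)G(b')\,db'.
\end{equation}
Since $\int|G^{(l)}|\lesssim\rho^{-2l}$ for $l\ge1$, the $b$ derivative of \eqref{Pexp} is a smooth function of $w_b$ near zero. It loses one derivative, and its bounds involve $R$ only through $\log R$.

Now use the transport estimate from Lemma~\ref{l:pass}, and $ae^{-\bar H}\lesssim NSd$. By induction on $n$,
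\[
|\p_x^m\p_b^{l+1}(\xi^{n+1}-\xi^n)|\lesssim a\,(dS^C)^nS^{C(1+m+l)},
\]
with $C$ independent of $m,l,n$. Choose $A$ so that $dS^C\le1/S$, and put $\bar\xi=\xi^{20K}$. Then $\p_b\bar\xi=O(hdS^C)$, and $\bar\xi$ solves the equation with barred coefficients up to $O(hR^{-10})$.

Before the window we take $w=0$. By Lemma~\ref{l:burst}, the residual is then $O(hR\epsilon_0dS^C)$ pointwise, so
\begin{equation}\label{res1}
\int\|\fr\|_{80}\,dt\lesssim k^{1/2}R^{3/2}\epsilon_0dS^C\le d^{1/3}.
\end{equation}

\noindent\textbf{Step 2: The linear wave.}
Let $w_1$ solve $\p_\tau w_1+\p_\sigma(\cA_0w_1+FH^0)=0$ and vanish at $\tau=-\infty$. With $\xi$ now denoting the variable dual to $\sigma$,
\[
\hat w_1=-i\xi\hat f(\xi)\int_{-\infty}^\tau e^{-i\xi(\tau-\tau')\cA_0}F\;\widehat{\tilde\chi}(\xi\tau')\,d\tau'.
\]
By Lemma~\ref{l:chain}(3), the range $|\tau'|\ge\rho^{-4}$ is negligible. The integral over all $\tau'$ equals $2\pi|\xi|^{-1}e^{-i\xi\tau\cA_0}\tilde\chi(\cA_0)F$. The support of $\tilde\chi$ meets the odd spectrum only at $c$. By the choice of $f$ and $\delta$, up to negligible errors,
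\begin{equation}\label{wave}
w_1=0\quad(\tau\le-\rho^{-4}),\qquad w_1=V(\sigma-c\tau)\,e(b)\quad(\tau\ge\rho^{-4}).
\end{equation}
At all times $w_1$ is $\la\mu^2$ in Sobolev norms on $\mathbb R\times I$, and it is negligible for $|\sigma|\ge P^2$.

\smallskip\noindent\textbf{Step 3: The quadratic correction.}
Let $Q$ be the quadratic term of \eqref{Pexp} at $w=e$; it is odd. With $V=V(\sigma-c\tau)$, put
\[
w_2=-V^2(\cA_0-c)^{-1}\big(Q-\langle Q,e\rangle e\big)-\tau\langle Q,e\rangle\,\p_\sigma(V^2)\,e.
\]
Then $(\p_\tau+\p_\sigma\cA_0)w_2=-\p_\sigma(V^2)Q$, and $w_2\la\mu^4P$. In the window take
\[
w=\chi_0(\sigma/S)\Big(w_1+1_{\tau>0}(1-\chi_0(\rho^4\tau))w_2\Big).
\]
Extend $w$ from $I$ to an odd function of all $b$, with the same bounds and vanishing near $b_c$.

By (S4), in the window and for $|\sigma|\le P^2$,
\begin{equation}\label{frozen}
\frac k\omega(u^e-\dot x_c)=O(S^{-1/3}),\qquad\frac h\hbar=1+O(S^{-1/3}).
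\end{equation}
Subtract the equation for $\bar\xi$ from \eqref{res}, and use Lemma~\ref{l:burst}. In Sobolev norms we obtain
\[
\frac\fr{h\omega}=\p_\tau w+\p_\sigma\big(\cP[b+w]+FH^0\big)+O(P^{-9}).
\]
Expand \eqref{Pexp}, placing one factor of each term in $L^2$. The linear terms cancel, up to an error $\la S^{-1}$ from the regularization of $\cA_0$. For $|\tau|\le2\rho^{-4}$ the remainder is $\la\mu^4$. At later times the quadratic terms in $w_1$ cancel as well, which leaves $\la\mu^6P$. Thus in the window
\begin{equation}\label{res2}
\int\|\fr\|_{40}\,dt\la\mu^4+\mu^6P^2\la P^{-4}.
\end{equation}

\noindent\textbf{Step 4: The exact solution.}
We apply Proposition~\ref{p:stab} with the present $k$ and $h$, and with $B=\rho^{-C}$. We have $[\sD^\beta Y^a_x]\le S^C$ before the window, and $[\sD^\beta Y^a_x]\la k\mu^2$ in it. Since $a/h\simeq Sd$, the integral condition in (F2) holds on both intervals. The derivatives of the external field are $O(S^C)$, and each $b$ derivative of $u^a$ carries a factor $r$ or $h$. This gives (F3), and the other conditions are immediate.

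Before the window, use $m=40$, the number of periods $S$, and \eqref{res1}. For $A$ large this gives $\|Y-Y^a\|_{40}\le d^{1/4}$. In the window, use $m=20$, the number of periods $2P$, and \eqref{res2}. For $\gamma$ small this gives
\begin{equation}\label{err}
\sum_{i\le20}\|\p_\sigma^i(Y-Y^a)\|_G\la P^{-4}.
\end{equation}
This proves part (1) of Proposition~\ref{p:stage}.

\subsection{The new hyperbolic point}
Now let $\psi^{\rm in}=0$. Take $J'=\{\alpha_*+rb:|U(b)-c|\le\mu E^2,\ b\text{ near }b_c\}$ and $\alpha_*'=\alpha_*+rb_c$.

\smallskip\noindent\textbf{Step 1: Particle equations.}
Put $\bar Y=Y^e+\xi_c+\bar\xi$, and define a vertical coordinate $\zeta$ near $b_c$ by $y=\bar Y(t,x,\zeta)$. The horizontal velocity is given by \eqref{vel}. The quantity $-\bar Y_b\,d\zeta/dt$ is the residual of the graph $\bar Y(\cdot,\zeta)$ in the true field. It is computed as in \eqref{res}, with $w=0$ at this label. The error $Y-Y^a$ enters through a nonsingular integral against $G$, which \eqref{err} controls.

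Using \eqref{wave}, and writing a dot for $d/d\tau$, we find
\[
\dot\sigma=\fu:=\frac k\omega\Big(u^e-\frac{dx_c}{dt}\Big)+\frac h\hbar U(\zeta)+\mathfrak e_1,\qquad
\dot\zeta=\fv:=1_{\tau\ge0}\Pi(\zeta)V'(\sigma-c\tau)+\mathfrak e_2.
\]
Before the window, both errors are $O(S^{-10})$ in $C^1_{\sigma,\zeta}$. In the window,
\[
\|\mathfrak e_1\|_{C^1}\le P^{-3/2},\qquad\int\|\mathfrak e_2\|_{C^1}\,d\tau\le P^{-3/2}.
\]
Along a particle on the curve $\zeta(\tau,\sigma,b)$,
\[
\frac{d}{d\tau}\zeta_\sigma=\fv_\sigma+(\fv_\zeta-\fu_\sigma)\zeta_\sigma-\fu_\zeta\zeta_\sigma^2,\qquad
\frac d{d\tau}\log\zeta_b=\fv_\zeta-\fu_\zeta\zeta_\sigma.
\]
Here $\int(\fu_\sigma)_-\,d\tau\le2$ and $|\fu_\zeta|\lesssim N$. Hence for $\tau\le0$, both $\zeta-b$ and $\zeta_\sigma$ are $O(P^{-3/2})$, and $\zeta_b=1+o(1)$.

For $\tau\ge0$ introduce
\[
s=\mu\tau\in[0,E],\qquad z=\sigma-c\tau,\qquad v=\frac{U(\zeta)-c}\mu,\qquad\mathcal J=\frac1{\zeta_b}.
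\]
Then $|v|\lesssim E^2$. By \eqref{frozen}, particles that start in $|z|\ge E^5$ never reach $|z|\le2$. Along them $\mathcal V''=O(\rho)$, so $\int|\fu_\zeta\zeta_\sigma|\,d\tau\lesssim N\rho E^2$ and $\mathcal J=1+o(1)$. For the other particles, let $p=\p_zv$ be the slope of the curve and $g(z)=\int_0^z\chi_0$. Then
\begin{equation}\label{ode}
z'=v+o,\qquad v'=g(z)+o,\qquad p'=\chi_0(z)-p^2+o,\qquad(\log\mathcal J)'=p+o.
\end{equation}
Here $o$ denotes terms of size $O(\rho^{1/2})$ in $L^1(0,E)$, as long as $|p|\le2$. It follows that
\begin{equation}\label{slope}
-C\rho^{1/2}\le p\le1+C\rho^{1/2}.
\end{equation}
In particular, all curves remain graphs.

\smallskip\noindent\textbf{Step 2: The amount of stretching.}
Let $s_b$ be the first time at which the curve $b$ meets the box $\{|z|\le\frac12,\ |v|\le\frac1{10}\}$, or $E$ if it never does. Note that $s_{b_c}=0$. We claim that
\begin{align}
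\log\mathcal J&\le E-s_b+C\sqrt E&&\text{everywhere on the curve $b$,}\label{up}\\
\log\mathcal J&\ge E-s_b-C&&\text{at $s=E$, $z=0$, on each curve $b'\in[b,b_c]$.}\label{low}
\end{align}

Before $s_b$ we have $(zv)'=v^2+zg(z)+o\ge\frac1{100}+o$. So a particle spends a bounded time in $|zv|\le20$. Before and after this period $|z|$ is monotone up to $o(1)$, and moves with speed at least $10$ while $|z|\le2$. Hence $\int_0^{s_b}\chi_0(z)\,ds\le C$, and \eqref{ode} gives $\int_0^{s_b}p^2\,ds\le C$. Now \eqref{up} follows from the Cauchy--Schwarz inequality and \eqref{slope}.

For \eqref{low} we may assume $s_b<E$, by \eqref{slope}. At time $s_b$, \eqref{slope} implies that on the curve $b$
\begin{equation}\label{out}
v\sgn z\ge-\tfrac15\qquad\text{for }\tfrac12\le|z|\le E^4,
\end{equation}
with room to spare, and on a larger range of $z$. The property persists, because $v\sgn z$ increases in $|z|\ge\frac12$, and particles enter this region with $v\sgn z\ge-o(1)$. It also holds on the curve $b_c$. Since the curves are ordered, it holds on the curve $b'$ for $s\ge s_b$.

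In $|z|\le1$ we have $(v+z)'=v+z+o$. So a particle with $|z|\ge\frac12$ which satisfies \eqref{out} cannot later reach $z=0$. The particle at $z=0$ at time $E$ has therefore been in $|z|\le\frac12$ since $s_b$. There $p'=1-p^2+o$, which proves \eqref{low}.

\smallskip\noindent\textbf{Step 3: Verification of (S1)--(S4).}
Let $x_*'$ be the point $z=0$ at $t=1$, and let $S'$ be the total $\psi_{yy}$ there on the curve $b_c$. By \eqref{vel}, the chain contributes $-(1+o(1))aU'(\zeta)/\hbar^2>0$ to $\psi_{yy}$. Thus $S'\simeq a/h^2\simeq Sd\,\Theta/r$, as claimed.

We have $E=(1+o(1))(\log S')^{3/2}$. The new constant $N'=\exp((\log S')^{4/5})$ exceeds $R^Ce^{C\sqrt E}$. The new curves lie at distance $\gtrsim h/N\gg S'^{-2}$ from the chain, and further from the other fronts. The bounds on $\sK$ then give (S1).

The new strain is $\omega(\fu_\sigma+\fu_\zeta\zeta_\sigma)$. By \eqref{slope}, the time integral of its negative part exceeds the old one by $O(\rho^{1/3})$. The slopes change by less than this, and $\psi_{yy}$ decreases by at most $R^{-1/8}$. Since $1/\log S-1/\log S'\gg\rho^{1/3}$, we get (S2).

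On the new curves $Y_\alpha=(1+o(1))\hbar/(r\mathcal J)$. So \eqref{up} and \eqref{low} give \eqref{mono}, and $\log\Theta'=\log\Theta+E+O(\sqrt E)$. The lowest curve has $v\ge E^2-CE$, while the central one has $|v|\le CE$. Their distance at $x_*'$ is thus $\gtrsim h\mu\ge S'^{-2}$. Also $r\mu\ge1/S'$. This proves (S3).

The strain is at most $S^C\le N'$. For the rest of (S4), note that the fields other than that of the chain contribute $O(S^C)$ to $\psi_{yy}$. Differentiate the contribution of the chain along the trajectory, using \eqref{vel}. For $X$ on the new central curve and $X'$ on the chain, \eqref{front} and \eqref{st2} give
\[
|\Delta Y_t|+|\Delta Y_x|\le R^C|X-X'|,
\]
because $|\cA_YY_x|\le aR^C$ and $|X-X'|\gtrsim h/N$. So this derivative is at most $R^CS'$. Over a time $S'^{-1/4}$, the relative change of $\psi_{yy}$ is therefore less than $S'^{-1/5}$. The proof of Proposition~\ref{p:stage} is complete.\hfill$\square$

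\section{Proof of blowup}\label{s:proof}

Suppose that Theorem~\ref{main} is false. Then every smooth datum has a solution in $L^\infty([0,1];H^s)$ for some $s>4$. Such solutions have $C^2$ flows, and they obey the following stability estimate.

Add a constant to $\Gamma$ so that $\Gamma\ge1$; this does not change \eqref{eq}. Given two solutions $\theta$ and $\tilde\theta$, pair the equation for $\vartheta=\tilde\theta-\theta$ with $\Gamma\vartheta$. The term $\nabla^\perp\Gamma\vartheta\cdot\nabla\tilde\theta$ drops out. What remains is the commutator of $\Gamma$ with $\nabla^\perp\Gamma\theta\cdot\nabla$, as in \cite[Section 2.1]{CJO}. It is bounded on $L^2$, since the symbol of $\Gamma$ satisfies $|\Gamma(\xi)-\Gamma(\xi')||\xi'|\lesssim|\xi-\xi'|\log(2+|\xi-\xi'|)$. Hence
\begin{equation}\label{ws}
\|(\tilde\theta-\theta)(t)\|_{L^2}\le C(\theta)\|(\tilde\theta-\theta)(0)\|_{H^1}.
\end{equation}
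In particular, solutions are unique, and the symmetry $\theta(-X)=\theta(X)$ is preserved.

\medskip\noindent\textit{1. Choice of the data.}
We place increasing fronts near $y=\pi/2$, and their mirror images near $y=-\pi/2$. The resulting data are even and periodic.

Let $S_1$ be large, and let $\theta^{(0)}$ be the steady state with $\p_y\theta^{(0)}=S_1\mathfrak g(S_1(y-\frac\pi2))$ for $0<y<\pi$. We call this front stage $0$. By \eqref{vel}, there is a height $y_1$ with $y_1-\frac\pi2\simeq S_1^{-1/2}$ at which $\psi_{yy}=S_1$. Label the horizontal lines near it by $\alpha\in J_1=[-1,1]$, with
\[
Y_0(0)=y_1,\qquad Y_0'(\alpha)=S_1^{-1}\exp\big(-(\log S_1)^{3/2}(\alpha+1)\big).
\]
The field of $\theta^{(0)}$ is then $S_1$-stretching, with $\alpha_*=0$.

Suppose that the field of $\theta^{(n-1)}$ is $S_n$-stretching, and that its curves, which we call the \emph{reference curves} of stage $n$, stay at distance at least $2S_n^{-2}$ from all fronts. Let $K_n$ be the largest $K\le K_0+n$ with $S_0(K)\le S_n$, and put $R_n=S_n^{K_n}$. Add to the data the source and the chain of Section~\ref{s:stage}, together with their mirror images. Let $\theta^{(n)}$ be the corresponding solution. The new fronts have total mass $O(1/R_n)$.

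\medskip\noindent\textit{2. Stability of the earlier stages.}
We show by a continuity argument in time that, in $\theta^{(n)}$, the following hold for $1\le l\le n$:
\begin{itemize}
\item[(B1)] the fronts of stages less than $l$ lie within $R_l^{-1/5}$ of the same fronts in $\theta^{(l-1)}$;
\item[(B2)] the fronts of stage $l$ lie within $R_l^{-1/8}$ of their reference curves.
\end{itemize}
Assume these on $[0,t]$. Then stage $l$ is at distance at least $S_l^{-2}$ from all earlier stages.

For stage $l$, let $\psi^{\rm out}$ be the field of the earlier fronts and of all mirror images. Let $\psi^{\rm in}$ be the field of the later fronts, cut off near them. Since $S_{l+1}=\Theta_l^{1+o(1)}$, the bounds on $\sK$ give \eqref{adm} when $K_0$ is large. So Proposition~\ref{p:stage}(1) applies, and it improves (B2).

Proposition~\ref{p:stab} applies to stage $0$ as well. Take the flat front as $Y^a$, with $k=1$ and with $1/h$, $B$, $P$ fixed powers of $S_1$; the residual is $O(R_1^{-1/6})$. By uniqueness, the fronts so obtained are those of $\theta^{(n)}$.

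To improve (B1), fix $l$. Let $\eta_i$ be the difference between the $i$th front of $\theta^{(n)}$ and that of $\theta^{(l-1)}$, for the $2l-1$ fronts of stages less than $l$. Both are bounded by $S_l^C$ in $C^{10}$. So by (B1) and interpolation, $\eta_i=O(R_l^{-1/10})$ in $C^2$, and \eqref{diff} applies. The residual is the difference of the two external fields. By the bounds on $\sK$,
\[
\|\fr_i\|_{L^2(dx\,d\nu_i)}\lesssim\sum_{i'}\frac{|\nu_i|^{1/2}|\nu_{i'}|^{1/2}}{\operatorname{dist}(i,i')^3}\|\eta_{i'}\|_{L^2(dx\,d\nu_{i'})}+R_l^{-1}S_l^C,
\]
where $i'$ runs over the other fronts of $\theta^{(l-1)}$, mirror images included. If the later of two fronts belongs to stage $l'\ge1$, its mass is $O(1/R_{l'})$ and their distance is at least $S_{l'}^{-A-1}$. So the coefficients in this sum are summable, uniformly in $l$.

Sum the first line of \eqref{diff} over $i$, in the norms $L^2(dx\,d\nu_i)$ and with $\ve=e^{-B^2}R_l^{-2}$. We have $\sum_i\int B^2\mathfrak b\le10^{-3}$ when $S_1$ is large, and $\sum_i\int\mathfrak c\le Cl$. Hence
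\[
\sum_i\|\eta_i\|_{L^2(dx\,d\nu_i)}\le R_l^{-9/10}.
\]
Interpolation in $x$ and the second line of \eqref{diff} give $\|\eta_i\|_{L^2}\le R_l^{-3/4}$. Interpolation with the Lipschitz bound gives $\|\eta_i\|_\infty\le R_l^{-1/3}$. This improves (B1).

Thus (B1) and (B2) hold on $[0,1]$. For the last stage $\psi^{\rm in}=0$, so by Proposition~\ref{p:stage}(2) the field of $\theta^{(n)}$ is $S_{n+1}$-stretching, with $\log S_{n+1}\simeq(\log S_n)^{3/2}$. The induction continues, and $S_n,K_n\to\infty$.

\medskip\noindent\textit{3. Conclusion.}
Fix $m$. For large $n$, the source of stage $n$ adds at most $S_n^{-K_n+C_m}$ to the data in $C^m$, where $C_m$ is independent of $K_n$. The chain adds at most $\Theta_n^{-1}R_n^{C_m}\le\Theta_n^{-1/2}$. Therefore $\theta^{(n)}(0)$ converges in $C^\infty(\T^2)$ to some $\theta_0$.

Let $\theta$ be the solution with data $\theta_0$. By \eqref{ws},
\[
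\|(\theta^{(n-1)}-\theta)(1)\|_{L^2}\le C(\theta)S_n^{-K_n/2}.
\]
By (S1) and (S4), $\p_y^2\Gamma\theta^{(n-1)}(1)\ge S_n/2$ on a ball of radius $S_n^{-18}$. Test against a nonnegative bump function of integral one supported in this ball. We obtain
\[
\|\p_y^2\Gamma\theta(1)\|_{L^\infty}\ge\tfrac12S_n-C(\theta)S_n^{C-K_n/2}\longrightarrow\infty.
\]
This contradicts $\theta(1)\in H^s$ with $s>4$, and proves Theorem~\ref{main}.\hfill$\square$

\end{document}
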